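\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Op}{\operatorname{Op}_h}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ee}{\mathbf{e}}

\begin{document}

\title{The lattice Laplacian in smooth curved domains: quantum ergodicity and weak mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the eigenvectors of the Dirichlet Laplacian on the points of a fine cubic grid that lie in a bounded domain of $\R^d$, $d\geq 2$. We assume only that the boundary is $C^\infty$ and that its Gauss curvature is nonzero almost everywhere, which is true of every real-analytic domain. We prove that almost all eigenvectors equidistribute in the domain and on the Fermi surface, and that quantum weak mixing holds. No hypothesis is made on the billiard flow. The proof shows that Wigner measures obey a transport equation with a diffusive boundary condition. Its main ingredient is a theorem of Ax--Schanuel type, valid for arbitrary formal curved mirrors, which implies that the waves diffracted at the boundary almost never recombine.
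\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Statement of the problem: lattice eigenvectors in a curved domain}

A basic problem in the spectral theory of graphs, and in the study of finite difference schemes, is to describe the eigenvectors of the Laplacian on the part of a fine grid contained in a given region. Let $\Omega\subset\R^d$, $d\geq2$, be a bounded connected open set. For $h>0$ put $\Omega_h:=\{n\in\Z^d: hn\in\Omega\}$, $N_h:=\#\Omega_h$ and
\[
H_hu(n):=-\frac12\sum_{|l|=1}u(n+l),\qquad n\in\Omega_h,
\]
where $u\in\ell^2(\Omega_h)$ is extended by zero. The usual $(2d+1)$-point approximation of $-\Delta$ is $2h^{-2}(H_h+d)$. We fix any orthonormal eigenbasis $(\psi_j)$ of $H_h$, with eigenvalues $E_j$. The \textbf{dispersion relation} and the \textbf{group velocity} are
\[
p(\xi):=-\sum_{a=1}^d\cos\xi_a,\qquad v(\xi):=\nabla p(\xi),\qquad \xi\in\T^d:=\R^d/2\pi\Z^d,
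\]
and the level sets of $p$ are the \textbf{Fermi surfaces}.

Two examples indicate what might be expected. In a cube, the functions $\prod_a\sin(\xi_an_a)$ form an eigenbasis. Most of them are spread over the whole cube, but each one involves only $2^d$ points of its Fermi surface. In a disc, the eigenfunctions of the \emph{continuous} Laplacian concentrate on annuli, because angular momentum is conserved; for the lattice operator no explicit eigenbasis is available. We shall address the following questions as $h\to0$.\medskip

\textbf{A.} Are most of the densities $|\psi_j|^2$ uniformly distributed on $\Omega_h$?\medskip

\textbf{B.} Are the correlations $\overline{\psi_j(n)}\psi_j(n+k)$ of most eigenvectors determined, in the weak sense, by the eigenvalue alone?\medskip

\textbf{C.} Are the off-diagonal matrix elements of an observable negligible when $(E_j-E_{j'})/h$ is close to a prescribed value? This is \textbf{quantum weak mixing}, in the sense of Zelditch \cite{Ze}.\medskip

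On discrete tori, McKenzie and Sabri \cite{MS} proved that the answer to \textbf{A} is positive and that the answer to \textbf{B} is negative. The answer to \textbf{C} is negative there as well \cite{BLS}. McKenzie and Sabri asked what happens under Dirichlet conditions, and Cao and Xiang \cite{CX} settled \textbf{A} for the cube. These works rely on an explicit diagonalization.

For curved boundaries, the evidence in the literature is numerical. Ul\v{c}akar and Vidmar \cite{UV} observed eigenstate thermalization in \textbf{tight-binding billiards} of Sinai type, and random matrix statistics were found in \cite{Yu} for lattice billiards with integrable shapes. The general quantum ergodicity theorems do not apply.\footnote{Those for continuous billiards \cite{GL,ZZ} require an ergodic billiard flow. Those for regular graphs \cite{ALM,An} require expanders with few short cycles.}

We shall prove that all three questions have a positive answer under the following hypothesis:
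\begin{equation}
\partial\Omega\text{ is }C^\infty\text{ and its Gauss curvature is nonzero almost everywhere.}\tag{\textbf{GC}}\label{GC}
\end{equation}
Here the Gauss curvature is the product of the principal curvatures. Every bounded domain with real-analytic boundary satisfies (\ref{GC}), since each component of the boundary has a point of nonzero curvature. So does every smooth convex body of positive curvature. In general $\Omega$ may have holes and the curvature may change sign.

\subsection{Quantum ergodicity and weak mixing}

An \textbf{observable} is a family of matrices $A_h(n,m)$, $n,m\in\Omega_h$, whose entries are uniformly bounded and vanish when $|n-m|$ exceeds a fixed constant. For a regular value $E\in(-d,d)$ of $p$, let $\kappa_E(k)$ be the mean of $e^{ik\cdot\xi}$ over $\{p=E\}$ with respect to surface measure divided by $|v|$. For the finitely many critical values set $\kappa_E(k):=\delta_{k0}$. The \textbf{microcanonical average} of $A_h$ is
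\[
\langle A_h\rangle(E):=\frac1{N_h}\sum_{n,m\in\Omega_h}A_h(n,m)\,\kappa_E(m-n).
\]

\begin{theorem}\label{main}
Suppose $\Omega$ satisfies (\ref{GC}). For every observable $(A_h)$, every $\tau\in\R$ and every family $\delta_h\geq 0$ tending to zero,
\[
\lim_{h\to0}\frac1{N_h}\sum_{|E_j-E_{j'}-h\tau|\leq h\delta_h}
\bigl|\langle\psi_j,A_h\psi_{j'}\rangle-\delta_{jj'}\langle A_h\rangle(E_j)\bigr|^2=0 .
\]
\end{theorem}

Taking $\tau=0$ and using a diagonal argument, one obtains:

\begin{corollary}
There are sets of indices $J_h$ with $\#J_h/N_h\to1$ such that, for all $\phi\in C(\overline\Omega)$ and $k\in\Z^d$,
\[
\sup_{j\in J_h}\Bigl|\sum_n\phi(hn)\overline{\psi_j(n)}\psi_j(n+k)-\frac{\kappa_{E_j}(k)}{|\Omega|}\int_\Omega\phi\Bigr|\longrightarrow0 .
\]
\end{corollary}

\begin{remark}
i) The result holds for each domain satisfying (\ref{GC}). There is no genericity assumption, and no average is taken over $h$ or over the position of the grid.

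ii) The cube shows that the conclusion may fail when the boundary is flat. Domains with flat faces or corners, including the two tables of \cite{UV}, are not treated here.

iii) The proof gives no rate of convergence. It says nothing about families of $o(N_h)$ eigenvectors, such as those which approximate a fixed number of continuous eigenfunctions.
\end{remark}

\subsection{Wigner measures and the kinetic limit}

The mechanism behind Theorem \ref{main} is diffraction by the staircase that replaces $\partial\Omega$ on the grid.\footnote{This effect was observed numerically in \cite{MBH}, under the name of internal Bragg diffraction.} Let $\nu(x)$ be the inward unit normal at $x\in\partial\Omega$. Two frequencies are \textbf{aliased} at $x$, written $\xi\sim\xi'$, if
\[
p(\xi)=p(\xi')\quad\text{and}\quad\xi'-\xi\in\R\nu(x)+2\pi\Z^d .
\]
A frequency is \textbf{incoming} if $v\cdot\nu<0$ and \textbf{outgoing} if $v\cdot\nu>0$. In Section \ref{half} we construct the \textbf{scattering matrix} $S_\nu(\xi',\xi)$ of a half-space. It maps the incoming frequencies of an aliasing class unitarily to the outgoing ones, and none of its entries vanishes.

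A \textbf{symbol} is a finite sum $a(x,\xi)=\sum_ka_k(x)e^{ik\cdot\xi}$ with $a_k\in C^\infty(\overline\Omega)$. Its quantization is the matrix $\Op(a)(n,n+k):=a_k(hn)$ on $\Omega_h$. The next result computes the \textbf{Wigner measure} of $\Op(a)$ after a time of order $1/h$.\footnote{For Wigner measures of functions on a lattice and the related Wigner series, see \cite{GMMP,Ma}.}

\begin{theorem}\label{kinetic}
Suppose $\Omega$ satisfies (\ref{GC}). For all symbols $a,b$ and all $t\geq0$,
\[
\lim_{h\to0}h^d\Tr\bigl(\Op(b)e^{-itH_h/h}\Op(a)e^{itH_h/h}\bigr)=\int_{\Omega\times\T^d}b\,f(t)\,dx\,d\xi ,
\]
where $f$ is the unique bounded solution of $\partial_tf+v(\xi)\cdot\nabla_xf=0$, $f(0)=a$, whose boundary trace $g$ satisfies
\begin{equation}\label{bc}
g(t,x,\xi')=\sum_{\xi\sim\xi',\ \xi\ \mathrm{incoming}}|S_{\nu(x)}(\xi',\xi)|^2g(t,x,\xi)
\end{equation}
for almost every $t>0$, $x\in\partial\Omega$ and outgoing $\xi'$.
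\end{theorem}

\subsection{Strategy of proof: absence of recombining trajectories}

Formula (\ref{bc}) adds intensities, whereas the scattering matrix adds amplitudes. We must therefore show that aliased incoming waves do not interfere. Interference is known to disappear when the measures involved are mutually singular. This principle was used by Miller \cite{Mi} at interfaces and by Maci\`a \cite{Ma} for aliased frequencies on a grid. We apply it to the measures that record where each wave was at time zero. These are mutually singular unless two branches of one trajectory meet again, which is the recombination problem of ray-splitting billiards \cite{JSS}. Two such branches form a closed chain in the following sense.

\begin{definition}
A \textbf{chain} of length $n$ consists of points $x_0,\dots,x_n\in\partial\Omega$ of nonzero Gauss curvature and of $\xi_1,\dots,\xi_n\in\R^d$ with a common value $E=p(\xi_j)$, such that
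\[
x_j-x_{j-1}=t_jv(\xi_j)\quad(1\leq j\leq n),\qquad \xi_{j+1}-\xi_j=\lambda_j\nu(x_j)\quad(1\leq j<n)
\]
for some $t_j,\lambda_j\in\R\setminus\{0\}$, and $v(\xi_j)$ is transversal to $\partial\Omega$ at $x_{j-1}$ and $x_j$. The chain is \textbf{closed} if $x_n=x_0$.
\end{definition}

\begin{theorem}\label{chains}
If $\partial\Omega$ is $C^\infty$, the initial data $(x_0,\xi_1)$ of closed chains form a null set in $\partial\Omega\times\R^d$.
\end{theorem}

This is an analogue of Ivrii's conjecture on periodic billiard orbits, and we begin as one does for that problem, with Taylor series at a density point \cite{SV}.\footnote{A proof of Ivrii's conjecture in the plane, which also involves differential algebra, has recently been announced in \cite{HHZ}; its authors report a separate proof by Peng and Wu. We do not use these results.} Here, however, the times $t_j$ may have either sign and each reflection has infinitely many branches. What we exploit is that the reflection law is linear in $\xi$, while the velocity is algebraic in $e^{i\xi}$. We use the method of differential forms of Ax \cite{Ax} and Rosenlicht \cite{Ro}. Ax's theorem itself is not enough, because a smooth boundary contributes arbitrary power series. We shall prove that the fields of \emph{all} formal functions of $x_0,\dots,x_n$, respectively, are algebraically independent (Theorem \ref{indep}).

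\subsection{Plan of the article}

Section \ref{nota} fixes the notation. The half-space problem is solved in Section \ref{half}, and Section \ref{bdry} relates it to the boundary traces of Wigner measures. Theorem \ref{kinetic} is proved in Section \ref{kin} and Theorem \ref{main} in Section \ref{qe}. Section \ref{alg}, which can be read independently, contains the algebraic tools and the proof of Theorem \ref{chains}.

\section{Notations and conventions}\label{nota}

Scalar products are antilinear in the first variable. The measure $d\xi$ on $\T^d$ has mass one, and $d\sigma$ is surface measure on $\partial\Omega$. We write $T_ku:=u(\cdot+k)$ and $H_0:=p(D)=-\frac12\sum_{|l|=1}T_l$; these operators act on $\ell^2(\Z^d)$ and on $L^2(\R^d)$. We set $X:=\Omega\times\T^d$.

We shall use the following elementary properties of the quantization:
\[
h^d\Tr(\Op(b)\Op(a))\to\int_Xab,\qquad \|\Op(a)^*-\Op(\bar a)\|=O(h).
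\]
If $a>0$ on $\overline X$, then $\Op(a)$ is within $O(h)$ of a nonnegative operator: extend $a$ to a positive function, quantize $\sqrt a$ on $\Z^d$, and compress its square to $\Omega_h$. For a polynomial $q$, the operator $q(H_h)-\Op(q\circ p)$ is uniformly bounded and has rank $O(h^{1-d})$. In particular, the distribution of the $E_j$ converges to the image of $d\xi$ under $p$.\medskip

\textbf{Chords.} Let $\Gamma:=\partial\Omega\times\T^d$, $\Gamma_\pm:=\{\pm v(\xi)\cdot\nu(x)>0\}$ and $d\gamma:=|v\cdot\nu|\,d\sigma\,d\xi$. For $z=(x,\xi)\in\Gamma_+$, let $\ell(z)$ be the first positive time at which $x+tv(\xi)$ meets $\partial\Omega$. Put $\Phi(z):=(x+\ell(z)v(\xi),\xi)$ and $\ell(\Phi z):=\ell(z)$. Up to null sets, $\Phi$ is a bijection from $\Gamma_+$ to $\Gamma_-$ which preserves $\gamma$, and $dx\,d\xi=dt\,d\gamma$ along the chords.

A bounded solution $f$ of the transport equation and its trace $g$ are, by definition, bounded functions such that, almost everywhere,
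\begin{equation}\label{char}
\begin{aligned}
g(t+\ell(z),\Phi z)&=g(t,z), && z\in\Gamma_+,\\
f(t,x-sv(\xi),\xi)&=g(t+s,x,\xi), && (x,\xi)\in\Gamma_-,\quad 0<s<\ell(x,\xi).
\end{aligned}
\end{equation}
The second line defines $f(t)$ for every $t$, continuously in $L^2(X)$, and
\begin{equation}\label{energy}
\|f(T)\|^2_{L^2}-\|f(0)\|_{L^2}^2=\int_0^T\Bigl(\int_{\Gamma_+}|g|^2d\gamma-\int_{\Gamma_-}|g|^2d\gamma\Bigr)dt .
\end{equation}

\textbf{Aliasing classes.} A unit vector $\nu$ is \textbf{irrational} if $k\cdot\nu\neq0$ for all $k\in\Z^d\setminus\{0\}$. Under (\ref{GC}), $\nu(x)$ is irrational for almost every $x$. For such a $\nu$, write $\eta$ for the projection of $\xi\in\R^d$ on $\nu^\perp$, and put
\[
\mathcal C(\eta,E):=\{\xi\in\eta+\R\nu:\ p(\xi)=E\}.
\]
This set projects bijectively onto an aliasing class in $\T^d$. By Sard's theorem, for almost every $(\eta,E)$ it is the union of a countable incoming part $\mathcal C_-$ and a countable outgoing part $\mathcal C_+$. Since $|v\cdot\nu|\,d\xi$ is a constant multiple of $d\eta\,dE$, every measurable $F\geq0$ on aliased pairs in $\T^d$ satisfies
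\begin{equation}\label{mt}
\int_{v\cdot\nu>0}\sum_{\xi\in\mathcal C_-}F(\xi',\xi)\,|v(\xi')\cdot\nu|\,d\xi'=\int_{v\cdot\nu<0}\sum_{\xi'\in\mathcal C_+}F(\xi',\xi)\,|v(\xi)\cdot\nu|\,d\xi .
\end{equation}
Each sum runs over the class of the integration variable.

\section{Scattering by a half-space}\label{half}

\subsection{Wave operators and boundary symbols}

Fix an irrational $\nu$. On $L^2(\R^d)$, let $\Pi$ be multiplication by $\mathbf 1_{\{y\cdot\nu>0\}}$ and set $H_\nu:=\Pi H_0\Pi$. This is the direct integral of the Dirichlet operators on the truncated lattices $(y+\Z^d)\cap\{y\cdot\nu>0\}$. For fixed $\eta$ it is a Wiener--Hopf operator with a quasi-periodic symbol.\footnote{The spectral and scattering theory of self-adjoint Toeplitz operators is developed in \cite{Rb,SY}. Our operators have infinitely many channels, and we prove directly what is needed.} With $\chi_\pm:=\mathbf 1_{\{\pm v\cdot\nu>0\}}(D)$, define
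\[
W_\pm:=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH_\nu}\Pi e^{-itH_0}\chi_\pm .
\]
To see that the limits exist, take $\widehat u\in C_c^\infty(\{\pm v\cdot\nu>0\})$ and write $u_s:=u(\cdot-s\nu)$. Integration by parts in $\xi\cdot\nu$ gives
\[
\|(1-\Pi)e^{-itH_0}u_s\|\leq C(1+s+|t|)^{-2},\qquad s\geq0,\quad\pm t\geq0 .
\]
Since $H_\nu\Pi-\Pi H_0=-\Pi H_0(1-\Pi)$, Cook's argument applies. It shows that $W_\pm^*W_\pm=\chi_\pm$, that $H_\nu W_\pm=W_\pm H_0$, and that $W:=W_++W_-$ satisfies
\begin{equation}\label{deep}
\lim_{s\to+\infty}\|Wu_s-u_s\|=0\qquad\text{for all }u\in L^2(\R^d).
\end{equation}

Call a bounded operator \textbf{covariant} if it commutes with the translations orthogonal to $\nu$ and with multiplication by $e^{2\pi im\cdot y}$, $m\in\Z^d$. The operators $W_\pm$ are covariant. A covariant operator $G$ acts separately on the cosets $y+\Z^d$, through matrices of the form
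\[
G(y+k,y)=g_k(y\cdot\nu),\qquad g_k\in L^\infty(\R).
\]
The Fourier transform, multiplied by $|v\cdot\nu|^{-1/2}$, identifies $L^2(\R^d)$ with $\int^\oplus\ell^2(\mathcal C(\eta,E))\,d\eta\,dE$. A covariant operator $B$ which commutes with $H_0$ is decomposable in this representation. Its matrices $B(\xi',\xi)$ are invariant under simultaneous translation by $2\pi\Z^d$, so we may regard them as matrices on the aliasing classes.

\begin{definition}
$\mathcal A_\nu$ is the set of covariant operators $G=\Pi G\Pi$ that commute with $H_\nu$. The \textbf{boundary symbol} of $G\in\mathcal A_\nu$ is $g(\xi):=(W^*GW)(\xi,\xi)$, $\xi\in\T^d$.
\end{definition}

\begin{lemma}\label{cesaro}
Let $G\in\mathcal A_\nu$. Then
\[
\lim_{R\to\infty}\frac1R\int_0^Rg_k(s)\,ds=\int_{\T^d}g(\xi)e^{ik\cdot\xi}d\xi\quad(k\in\Z^d),\qquad\int_{\T^d}g\;v\cdot\nu\,d\xi=0 .
\]
\end{lemma}

\begin{proof}
The map $u\mapsto u_s$ acts on $\ell^2(\mathcal C)$ as the diagonal matrix $e^{-is\xi\cdot\nu}$, and the numbers $\xi\cdot\nu$, $\xi\in\mathcal C$, are distinct. Averaging in $s$ therefore removes the off-diagonal entries of $W^*GW$. Together with (\ref{deep}), this gives
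\[
\frac1R\int_0^R\langle w_s,Gu_s\rangle\,ds\to\langle w,g(D)u\rangle .
\]
The first claim follows on taking for $u$ the indicator of a small ball and $w=T_{-k}u$.

We have $\Pi[H_0,G]\Pi=0$. The diagonal entries of this identity read
\[
\sum_{|l|=1}\bigl(g_l(s)-g_l(s-l\cdot\nu)\bigr)=0
\]
for $s>0$. For $s<0$ each term vanishes, because $G=\Pi G\Pi$. Integrating over $s<r$ we get $\sum_l\int_{r-l\cdot\nu}^rg_l=0$. Now average over $0<r<R$, let $R\to\infty$, and use $\sum_{|l|=1}l\,e^{il\cdot\xi}=2iv(\xi)$.
\end{proof}

\subsection{The scattering matrix}

Set $S=S_\nu:=W_+^*W_-$. Being built from strong limits, it depends measurably on $\nu$.

\begin{proposition}\label{Smat}
For almost every class, $S:\ell^2(\mathcal C_-)\to\ell^2(\mathcal C_+)$ is unitary and all its entries are nonzero. Moreover, for every $G\in\mathcal A_\nu$,
\begin{equation}\label{inout}
W_+^*GW_+=S\,(W_-^*GW_-)\,S^* .
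\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: unitarity.} The projection $W_-W_-^*$ belongs to $\mathcal A_\nu$. Its boundary symbol equals $1$ at incoming frequencies and $(SS^*)(\xi,\xi)\leq1$ at outgoing ones. As $\int v\cdot\nu\,d\xi=0$, Lemma \ref{cesaro} forces $(SS^*)(\xi,\xi)=1$ for almost every outgoing $\xi$. A nonnegative matrix with zero diagonal is zero, so $SS^*=\chi_+$. In the same way $S^*S=\chi_-$. Hence $W_+$ and $W_-$ have the same range, $W_+=W_-S^*$, and (\ref{inout}) follows.\medskip

\textbf{Step 2: the entries.} Fix $\eta$ outside a null set and work in $L^2(\R)$, in the normal variable. Let $\zeta$ be the Fourier multiplier $(\xi\cdot\nu+i)/(\xi\cdot\nu-i)$. It restricts to an isometry $V$ of $L^2(\R_+)$, and $1-VV^*$ has rank one. Since $V^*H_\nu V=H_\nu$, the commutator $[H_\nu,V]=(1-VV^*)H_\nu V$ has rank at most one. For $w=\chi_+w$ and $u=\chi_-u$, put
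\[
\varphi(t):=\langle e^{-itH_\nu}W_+w,\,Ve^{-itH_\nu}W_-u\rangle .
\]
The definition of $W_\pm$ gives $\varphi(-\infty)=\langle w,S\zeta u\rangle$ and $\varphi(+\infty)=\langle w,\zeta Su\rangle$. Moreover,
\[
\varphi'(t)=\langle e^{-itH_0}w,\alpha\rangle\langle\beta,e^{-itH_0}u\rangle
\]
for two fixed vectors $\alpha,\beta\in L^2(\R)$. Take $u,w$ with bounded norms in the fibers $\ell^2(\mathcal C)$. Integrating in $t$ and using Plancherel's formula in $E$, we find for almost every $E$
\[
\bigl(\zeta(\xi')-\zeta(\xi)\bigr)S(\xi',\xi)=2\pi\,\alpha(\xi')\overline{\beta(\xi)},\qquad\xi'\in\mathcal C_+,\quad\xi\in\mathcal C_- .
\]
The first factor never vanishes. A unitary matrix has no zero row or column, so $\alpha$ has no zero on $\mathcal C_+$ and $\beta$ has none on $\mathcal C_-$. Therefore no entry of $S$ vanishes.
\end{proof}

Unitarity and (\ref{mt}) show that a bounded function $g$ on $\Gamma$ obeying (\ref{bc}) satisfies
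\begin{equation}\label{jensen}
\int_{\Gamma_-}|g|^2d\gamma-\int_{\Gamma_+}|g|^2d\gamma=\int_{\Gamma_+}\sum_{\xi\in\mathcal C_-}|S(\xi',\xi)|^2|g(x,\xi')-g(x,\xi)|^2d\gamma(x,\xi').
\end{equation}
By (\ref{energy}), the problem in Theorem \ref{kinetic} has at most one bounded solution, and $\|f(t)\|_{L^2}\leq\|a\|_{L^2}$.

\section{Wigner measures at the boundary}\label{bdry}

In this section and the next we fix a sequence $h\to0$ and take all limits along a free ultrafilter. Let $(\rho_h)$ be uniformly bounded operators on $\ell^2(\Omega_h)$, and put $\rho_h(t):=e^{-itH_h/h}\rho_he^{itH_h/h}$. The formula
\[
\int_Xb\,f(t)=\lim h^d\Tr(\Op(b)\rho_h(t))
\]
defines $f(t)\in L^\infty(X)$. Indeed, if $0\leq\rho_h\leq1$ and $b\geq0$, the limit lies between $0$ and $\int b$; the general case follows by linearity. The traces are equicontinuous in $t$: one has $\|[H_h,\Op(b)]\|=O(h)$ when $b$ vanishes near $\partial\Omega$, and a boundary layer of width $\varepsilon$ contributes $O(\varepsilon+h)$. Thus the convergence is locally uniform in $t$.

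\begin{proposition}\label{trace}
There is a bounded measurable family $G_{t,x}\in\mathcal A_{\nu(x)}$, defined for almost every $(t,x)\in\R\times\partial\Omega$, with the following properties.

i) It depends linearly on $(\rho_h)$. It is nonnegative if $\rho_h\geq0$, equal to $\Pi$ if $\rho_h=1$, and zero if $\|\rho_h\|\to0$.

ii) The function $f$ solves the transport equation, and its trace $g(t,x,\cdot)$ is the boundary symbol of $G_{t,x}$.
\end{proposition}

Let $r$ be the signed distance to $\partial\Omega$, positive in $\Omega$, and put $s_n:=r(hn)/h$. For $y$ near $\partial\Omega$, let $y^\flat$ be the nearest boundary point.

\begin{lemma}\label{equi}
For $\phi\in C_c^\infty(\partial\Omega\times\R)$, one has $h^{d-1}\sum_n\phi((hn)^\flat,s_n)\to\int\phi\,d\sigma\,ds$.
\end{lemma}

\begin{proof}
Put $F(y):=\phi(y^\flat,r(y)/h)$. By Poisson's formula, the sum equals $\sum_mh^{-1}\widehat F(2\pi m/h)$. Since $\|\partial^\alpha F\|_{L^1}=O(h^{1-|\alpha|})$, the terms decay rapidly in $m$, uniformly in $h$. The term of index $m$ is
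\[
\int\phi(x,s)e^{-2\pi ism\cdot\nu(x)}e^{-2\pi im\cdot x/h}\,d\sigma(x)\,ds+O(h).
\]
For $m\neq0$, the tangential gradient of $m\cdot x$ is nonzero almost everywhere. The term then tends to zero by the Riemann--Lebesgue lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{trace}]
\textbf{Step 1: construction.} Extend the matrix $\rho_h(t;n,m)$ by zero. By Lemma \ref{equi}, there are bounded functions $g_k$ such that, for all test functions $\phi$,
\[
h^{d-1}\int\sum_n\phi(t,(hn)^\flat,s_n)\,\rho_h(t;n+k,n)\,dt\to\int\phi\,g_k(t,x,s)\,dt\,d\sigma\,ds .
\]
Define $G_{t,x}(y+k,y):=g_k(t,x,y\cdot\nu(x))$. This is linear in $(\rho_h)$, so we may assume $0\leq\rho_h\leq1$. For bounded $s_n$ and fixed $l$,
\begin{equation}\label{shift}
s_{n+l}=s_n+l\cdot\nu((hn)^\flat)+O(h).
\end{equation}
For a finitely supported sequence $(c_k)$ we have
\[
0\leq\sum_{k,l}\bar c_kc_l\,\rho_h(t;n+k,n+l)\leq\sum_k|c_k|^2 .
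\]
Testing with $\phi\geq0$ and using (\ref{shift}), we get the same bounds for $\sum\bar c_kc_l\,g_{k-l}(t,x,s+l\cdot\nu)$ almost everywhere. So $G_{t,x}$ is a covariant operator between $0$ and $1$. Also $g_k=0$ if $s<0$ or $s+k\cdot\nu<0$, which means $G=\Pi G\Pi$.

If $n,n+k\in\Omega_h$, then
\begin{equation}\label{heis}
h\,\partial_t\rho_h(t;n+k,n)=\frac i2\sum_{|l|=1}\bigl(\rho_h(t;n+k+l,n)-\rho_h(t;n+k,n-l)\bigr).
\end{equation}
Test this with $\phi$ supported in $\{s>0,\ s+k\cdot\nu>0\}$. The left side tends to zero after an integration by parts in $t$, and we obtain $\Pi[H_0,G]\Pi=0$. Hence $G_{t,x}\in\mathcal A_{\nu(x)}$, and i) is clear.\medskip

\textbf{Step 2: identification of the trace.} Let $\beta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $\phi\in C_c^\infty(\R\times\R^d)$ and $R>|k|$, put $B(t,n):=\phi(t,hn)\beta(s_n/R)$. Summation by parts in (\ref{heis}) gives
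\[
h^d\int\sum_n\Bigl(\partial_tB\,\rho_h(t;n+k,n)+\sum_{|l|=1}\frac{B(t,n+l)-B(t,n)}{2ih}\,\rho_h(t;n+k+l,n)\Bigr)dt=0 .
\]
Set $b:=\phi\,e^{ik\cdot\xi}$ and pass to the limit in $h$. The increments of $\phi$ give a volume term and those of $\beta$ give a boundary term:
\[
\int_{\R\times X}(\partial_tb+v\cdot\nabla_xb)f+\frac1{2i}\sum_{|l|=1}\int\phi\Bigl(\beta\Bigl(\frac{s+l\cdot\nu}R\Bigr)-\beta\Bigl(\frac sR\Bigr)\Bigr)g_{k+l}\,ds\,d\sigma\,dt=0 .
\]
Now let $R\to\infty$. By Lemma \ref{cesaro} and dominated convergence,
\[
\int_{\R\times X}(\partial_tb+v\cdot\nabla_xb)f+\int_{\R\times\Gamma}b\,g\;v\cdot\nu\,d\sigma\,d\xi\,dt=0 .
\]
By density this holds for all $b\in C_c^1(\R\times\overline X)$. Taking $b$ supported in a tube around a transversal chord gives (\ref{char}). Since $f$ is weakly continuous in $t$, the second line of (\ref{char}) is valid for every $t$.
\end{proof}

\section{The kinetic limit}\label{kin}

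\subsection{Source measures}

We apply Proposition \ref{trace} to $\rho_h=\Op(a)$, and denote the resulting objects by $G[a]$ and $g[a]$. In this case $f(0)=a$.

Let $a$ run through a countable dense space of symbols over $\mathbb Q(i)$. For almost every $(t,x)$ and almost every class, $a\mapsto W_-^*G_{t,x}[a]W_-$ extends to a positive unital map from $C(\overline X)$ to the operators on $\ell^2(\mathcal C_-)$. It is therefore integration against a positive operator-valued measure $P$ on $\overline X$, of total mass $1$. By (\ref{inout}),
\[
g[a](t,z)=\int_{\overline X}a\,d\mu_{t,z},
\]
where the probability measures $\mu_{t,z}$ are given by
\begin{equation}\label{source}
\mu_{t,x,\xi}=P(\xi,\xi)\quad(\xi\in\mathcal C_-),\qquad\mu_{t,x,\xi'}=(SPS^*)(\xi',\xi')\quad(\xi'\in\mathcal C_+).
\end{equation}
We call them \textbf{source measures}. From (\ref{char}) we have, almost everywhere,
\begin{equation}\label{prop}
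\mu_{t+\ell(z),\Phi z}=\mu_{t,z}\ \text{ on }\Gamma_+,\qquad\mu_{t,x,\xi}=\delta_{(x-tv(\xi),\xi)}\ \text{ on }\Gamma_-\text{ if }0<t<\ell(x,\xi).
\end{equation}

Outside a null set, the maps $\Phi^{\pm1}$ and the aliasing relation are given by countably many local diffeomorphisms. Hence there is a Borel set $\Gamma^0\subset\Gamma_+\cup\Gamma_-$ of full measure, stable under $\Phi^{\pm1}$ and under aliasing, on which the curvature is nonzero and the normal is irrational. By Theorem \ref{chains}, we may also assume that no closed chain starts in $\Gamma^0$.

A \textbf{broken trajectory} follows finitely many chords with endpoints in $\Gamma^0$, at velocity $v$. At each reflection its frequency is replaced by any aliased outgoing frequency. For $t>0$ and $z\in\Gamma^0$, let $\mathcal O(t,z)\subset X$ be the countable set of positions at time $0$ of the broken trajectories that are at $z$ at time $t$. The set $\{(t,z,y):y\in\mathcal O(t,z)\}$ is a countable union of Borel graphs.

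\begin{lemma}\label{support}
For almost every $t>0$ and $z\in\Gamma$, the measure $\mu_{t,z}$ is concentrated on $\mathcal O(t,z)$.
\end{lemma}

\begin{proof}
Put $u(t,z):=\mu_{t,z}(\overline X\setminus\mathcal O(t,z))$. Fix $(t,x)$ and a class. All its outgoing frequencies have the same set of origins, namely $\mathcal O:=\bigcup_{\xi\in\mathcal C_-}\mathcal O(t,x,\xi)$. Let $Q:=P(\overline X\setminus\mathcal O)$ and $F(\xi',\xi):=|(SQ^{1/2})(\xi',\xi)|^2$. By (\ref{source}),
\[
\sum_{\xi\in\mathcal C_-}F(\xi',\xi)=u(t,x,\xi'),\qquad\sum_{\xi'\in\mathcal C_+}F(\xi',\xi)=Q(\xi,\xi)\leq u(t,x,\xi).
\]
So (\ref{mt}) yields $\int_{\Gamma_+}u(t)\,d\gamma\leq\int_{\Gamma_-}u(t)\,d\gamma$. On the other hand, (\ref{prop}) gives
\[
\int_0^T\!\!\int_{\Gamma_-}u\,d\gamma\,dt=\int_0^T\!\!\int_{\Gamma_+}u\,\mathbf 1_{\{t+\ell<T\}}\,d\gamma\,dt .
\]
Thus $u=0$ almost everywhere on $\{z\in\Gamma_+,\ 0<t<T\leq t+\ell(z)\}$. Letting $T$ run through the rationals, we get $u=0$ on $\Gamma_+$. By (\ref{prop}), the same holds on $\Gamma_-$.
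\end{proof}

\subsection{Proof of Theorem \ref{kinetic}}

Let $(x,\xi),(x,\tilde\xi)\in\Gamma^0$ be distinct, aliased and incoming. We claim that $\mathcal O(t,x,\xi)$ and $\mathcal O(t,x,\tilde\xi)$ are disjoint. Otherwise, two different broken trajectories start on the same chord and reach $x$ at the same time. Neither is an initial part of the other, so they separate at a reflection, with distinct aliased outgoing frequencies. Follow the first one backwards from $x$ to that reflection, and then the second one forwards to $x$. Lifting the frequencies successively to $\R^d$, we obtain a closed chain that starts in $\Gamma^0$. This is a contradiction.

By Lemma \ref{support}, the diagonal entries $P(\xi,\xi)$, $\xi\in\mathcal C_-$, are therefore mutually singular. For every Borel set $B$, positivity gives
\[
|P(B)(\xi,\tilde\xi)|^2\leq P(B)(\xi,\xi)\,P(B)(\tilde\xi,\tilde\xi).
\]
An off-diagonal entry of $P$ is thus absolutely continuous with respect to two mutually singular measures, and so it vanishes. Now (\ref{source}) becomes
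\[
\mu_{t,x,\xi'}=\sum_{\xi\in\mathcal C_-}|S(\xi',\xi)|^2\mu_{t,x,\xi}.
\]
Integrating $a$ against this identity gives (\ref{bc}). By uniqueness, the limit does not depend on the sequence or on the ultrafilter, so it exists as $h\to0$.\qed

\section{Matrix elements of observables}\label{qe}

\subsection{Time-harmonic solutions of the kinetic equation}

\begin{lemma}\label{ergodic}
Let $g\in L^\infty(\Gamma)$ satisfy (\ref{bc}), and suppose $g\circ\Phi=e^{i\tau\ell}g$ on $\Gamma_+$. If $\tau\neq0$, then $g=0$. If $\tau=0$, then $g$ is a function of $p(\xi)$ alone.
\end{lemma}

\begin{proof}
The left side of (\ref{jensen}) vanishes. As $S$ has no zero entry, $g(x,\cdot)$ is constant on almost every class. It is thus a function of $(\eta,E)$, which we extend by zero where the class is empty. This function is invariant under translation of $\eta$ by the projection of $2\pi\Z^d$, a dense subgroup of $\nu^\perp$. Hence $g(x,\xi)=c(x,p(\xi))$ for some function $c$.

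For almost every chord from $x$ to $x'$ at energy $E$, we have $c(x',E)=e^{i\tau\ell}c(x,E)$. The reversed chord, of frequency $-\xi$, gives the same relation with $x$ and $x'$ exchanged. Therefore $(1-e^{2i\tau\ell})g=0$. The level sets of $\ell$ are null, because $\ell$ is homogeneous of degree $-1$ in $v$, and $\xi\mapsto v(\xi)$ is a local diffeomorphism almost everywhere. This settles the case $\tau\neq0$.

Let $\tau=0$. The Gauss map $v/|v|$ of the Fermi surfaces is nondegenerate near the minimum of $p$, hence almost everywhere by analyticity. So, for almost every $E$, there is a nonempty symmetric open set $U$ of directions such that $c(x,E)=c(x',E)$ for almost every chord with direction in $U$. Fix such an $E$.

Given any $x^0\in\partial\Omega$, Sard's theorem shows that almost every inward direction in $U$ gives a chord which is transversal at both ends $x^0,x^1$. All pairs near $(x^0,x^1)$ are joined by such chords. By Fubini's theorem, $c(\cdot,E)$ is almost everywhere equal to one and the same constant near $x^0$ and near $x^1$. In particular it is constant on each component of $\partial\Omega$.

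Finally, fix $u\in U$ and one of these constant values. Let $x^0$ maximize $x\cdot u$ on the union of the components that carry this value. Then $\nu(x^0)=\pm u$. If $\nu(x^0)=u$, a transversal chord in a direction close to $u$ contradicts maximality. Hence $\nu(x^0)=-u$, and $\Omega$ lies on the bounded side of the component through $x^0$. This is the outer component of $\partial\Omega$, so there is only one value.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

For a family of matrices $A=(A_h)$, define the positive measures
\[
m_h^A:=h^d\sum_{j,j'}|\langle\psi_j,A_h\psi_{j'}\rangle|^2\,\delta_{(E_j-E_{j'})/h}.
\]
Their Fourier transforms are $\widehat m_h^A(t)=h^d\Tr(A_h^*e^{-itH_h/h}A_he^{itH_h/h})$. The quantity
\[
[A]:=\limsup_{h\to0}m_h^A([\tau-\delta_h,\tau+\delta_h])^{1/2}
\]
is a seminorm, bounded by $\|A\|_2:=\limsup h^{d/2}\|A_h\|_{HS}$. We must show that $[A-\langle A\rangle(H_h)]=0$. For observables of a given range, $\|\langle A\rangle(H_h)\|_2\leq C\|A\|_2$, so this property passes to limits in $\|\cdot\|_2$.\medskip

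\textbf{Step 1: symbols.} Let $A_h=\Op(a)$, and let $a^\circ(p(\xi))$ be the orthogonal projection of $a$ on the functions of $p$ in $L^2(X)$. By Theorem \ref{kinetic} and L\'evy's continuity theorem, $m_h^A$ converges weakly to a measure $m$ with $\widehat m(t)=\int\bar a f(t)$ for $t\geq0$. Hence
\[
[A]^2\leq m(\{\tau\})=\lim_{T\to\infty}\frac1T\int_0^Te^{i\tau t}\int_X\bar a\,f(t)\,dt .
\]
Let $(f^\sharp,g^\sharp)$ be a weak-$*$ limit point of the averages $T^{-1}\int_0^Te^{i\tau t}(f,g)\,dt$. By (\ref{char}), $g^\sharp$ satisfies the hypotheses of Lemma \ref{ergodic}, and $f^\sharp(x-sv,\xi)=e^{-i\tau s}g^\sharp(x,\xi)$ along the chords. So $f^\sharp$ is a function of $p$, possibly zero, and $\|f^\sharp\|_{L^2}\leq\|a\|_{L^2}$. This gives
\begin{equation}\label{var}
[\Op(a)]^2\leq\|a^\circ\circ p\|_{L^2(X)}\|a\|_{L^2(X)} .
\end{equation}

With the representative of $a^\circ$ given by the $\kappa_E$, the functions $\langle A_h\rangle$ converge uniformly to $a^\circ$, which is bounded and continuous off a finite set. By the facts recalled in Section \ref{nota}, every polynomial $q$ satisfies
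\[
[A-\langle A\rangle(H_h)]\leq[\Op(a-q\circ p)]+\|(a^\circ-q)\circ p\|_{L^2(X)} .
\]
Apply (\ref{var}) to $a-q\circ p$ and let $q\circ p\to a^\circ\circ p$ in $L^2$. The right side tends to zero.\medskip

\textbf{Step 2: oscillating coefficients.} Let $A_h=b_hT_k$, where the functions $b_h$ are uniformly bounded and supported in $\{r(hn)\geq\varepsilon\}$. Suppose that the step functions $b_h(\lfloor x/h\rfloor)$ tend weakly to zero. Then $\langle A_h\rangle\to0$ uniformly.

For $|t|<\varepsilon/(6d)$, a comparison of the exponential series shows that replacing $H_h$ by $H_0$ changes $\widehat m^A_h(t)$ by $o(1)$. Thus, with $J_0$ the Bessel function,
\[
\widehat m_h^A(t)=h^d\int_{\T^d}|\widehat b_h(\theta)|^2\prod_{a=1}^dJ_0\Bigl(\frac{2t}h\sin\frac{\theta_a}2\Bigr)d\theta+o(1).
\]
The measures $h^d|\widehat b_h|^2d\theta$ have bounded mass. By weak convergence, their mass on $\{|\theta|\leq Rh\}$ tends to zero for each $R$. Since $J_0$ vanishes at infinity, $\widehat m_h^A(t)\to0$ boundedly for $0<|t|<\varepsilon/(6d)$. Integrate against a function supported in this time interval, with a nonnegative Fourier transform that is positive at $\tau$. We obtain $[A]=0$.\medskip

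\textbf{Step 3: conclusion.} Write a general observable as a finite sum $\sum_ka_{k,h}T_k$. It suffices to argue along subsequences, so we may assume that the step functions $a_{k,h}(\lfloor x/h\rfloor)$ converge weakly to some $a_k\in L^\infty(\Omega)$. Split $a_{k,h}$ into the cell averages of $a_k$ and a weakly null remainder. Approximate $a_k$ in $L^2$ by smooth functions, and cut off the remainder near $\partial\Omega$. Up to an arbitrarily small error in $\|\cdot\|_2$, the observable is then a sum of terms treated in Steps 1 and 2.\qed

\section{Tools from differential algebra and proof of Theorem \ref{chains}}\label{alg}

\subsection{Local geometry of chains}

Call $\xi$ \textbf{regular} if $p''(\xi)$ is invertible, $v\cdot(p'')^{-1}v\neq0$, and the map
\[
\ee(\xi):=\frac{(p'')^{-1}v}{v\cdot(p'')^{-1}v}
\]
has an invertible differential at $\xi$. These conditions are rational in $e^{i\xi}$. They hold for small $\xi\neq0$, where $\ee$ is close to the inversion $\xi/|\xi|^2$. So almost every $\xi$ is regular.

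At a regular $\xi$ and for $t\neq0$, the map $(\xi,t)\mapsto(E,w):=(p(\xi),tv(\xi))$ has an invertible differential. Write $\xi=\Xi(E,w)$ for its local inverse, and put $M:=\partial_w\Xi$. Then $\partial_E\Xi=\ee(\Xi)$. Since $\Xi=\nabla_w(w\cdot\Xi)$ is homogeneous of degree zero in $w$,
\begin{equation}\label{rank}
M\text{ and }\partial_EM=\ee'(\Xi)M\text{ are symmetric, with kernel }\R w .
\end{equation}

By the implicit function theorem, the chains of length $n$ form a manifold of dimension $2d-1$. Each of $(x_{j-1},\xi_j)$ and $(x_j,\xi_j)$ is a system of local coordinates on it. In particular, all frequencies of almost every chain are regular. We fix such a chain and call it the \textbf{base chain}. Put $\nu_j:=\nu(x_j)$, $w_j:=x_j-x_{j-1}$, and let $M_j$ be the matrix $M$ of the $j$-th segment. Near the base chain the following hold.\medskip

(a) $(x_{j-1},x_j,E)$ are local coordinates, because $\xi_j=\Xi(E,w_j)$.\smallskip

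(b) $(\xi_j,\xi_{j+1})$ is a local diffeomorphism to the hypersurface $\{p(\xi)=p(\xi')\}$. Indeed, $\xi_{j+1}-\xi_j$ determines $\nu_j$, which determines $x_j$ because the curvature is nonzero.\smallskip

(c) $M_j$ maps the tangent spaces of $\partial\Omega$ at $x_{j-1}$ and at $x_j$ isomorphically onto $w_j^\perp$, and $\nu_{j-1}\notin w_j^\perp$.

\subsection{The independence theorem}

Write $\xi_1=\xi_0+\lambda_0\nu_0$ with $\xi_0$ tangent to $\partial\Omega$ at $x_0$. Let $\eta\in\R^{d-1}$ be the components of $\xi_0$ in a smooth tangent frame. We use $(x_0,\eta,E)$ as coordinates, with partial derivatives $\partial_1,\dots,\partial_{2d-1}$.

From now on, every smooth function is replaced by its Taylor series at the base chain. Let $\mathbb M$ be an algebraic closure of the fraction field of the ring of complex formal power series. The $\partial_m$ extend to commuting derivations of $\mathbb M$, with common kernel $\C$.

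For each $j$, choose $d-1$ Cartesian coordinates $s=(s_a)$ of $x_j$ which parametrize $\partial\Omega$ locally. Let $K_j$ be the set of elements of $\mathbb M$ whose gradient is an $\mathbb M$-linear combination of the gradients of the $s_a$. This is the field of \textbf{formal functions of $x_j$}. Completing $s$ to a coordinate system, one sees that $K_j$ is an algebraically closed field with commuting derivations $\partial/\partial s_a$, for which the chain rule holds. It contains the components of $x_j$ and $\nu_j$. Since the Gauss map is a local diffeomorphism, we also have:\medskip

(d) The components of $\nu_j$ are linearly independent over $\C$.

\begin{theorem}\label{indep}
The fields $K_0,\dots,K_n$ and the elements $\eta_1,\dots,\eta_{d-1}$, $E$, $\lambda_0,\dots,\lambda_{n-1}$ are algebraically independent over $\C$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{chains}]
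Suppose the closed chains of some length $n\geq1$ have positive measure. Choose as base chain a density point of this set, with regular frequencies. Then $x_n-x_0$ vanishes to infinite order there. So $K_0\cap K_n$ contains the components of $x_0$, which are not all constant. This contradicts Theorem \ref{indep}.
\end{proof}

For fields $\C\subset F\subset L$, denote by $\Lambda_{L/F}$ the $L$-vector space of K\"ahler differentials. Recall that elements of $L$ are algebraically independent over $F$ exactly when their differentials are linearly independent. A derivation $\partial$ of $L$ which preserves $F$ acts on $\Lambda_{L/F}$ by the \textbf{Lie derivative} $\mathcal L_\partial(a\,db)=\partial a\,db+a\,d(\partial b)$. We need two standard facts.

\begin{lemma}\label{std}
i) If $\sum_\alpha c_\alpha\,du_\alpha/u_\alpha=du$ in $\Lambda_{L/F}$, with $c_\alpha\in\C$, then both sides vanish.

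ii) Let $\mathcal V$ be a set of derivations of $L$ with common kernel $K$, and let $V$ be a $K$-vector space. An $L$-subspace of $L\otimes_KV$ which is stable under $Y\otimes1$ for all $Y\in\mathcal V$ is spanned by its intersection with $V$.
\end{lemma}

\begin{proof}
For i), regroup the terms so that the $c_\alpha$ are linearly independent over $\mathbb Q$. Proposition 4 of \cite{Ro} then states that $u$ and all the $u_\alpha$ are algebraic over $F$. For ii), we may assume $\dim V<\infty$. Take a basis of the subspace in reduced echelon form. The derivative of a basis vector lies in the subspace and has zero pivot entries, so it vanishes.
\end{proof}

Let $F_n$ be the algebraic closure in $\mathbb M$ of the field generated by all the objects in Theorem \ref{indep}. Put $Z_j:=e^{i\xi_j}$, componentwise. The equations $p(\xi_j)=E$ and $t_jv(\xi_j)=w_j$ are algebraic in $(Z_j,t_j)$, with an invertible Jacobian. Hence $Z_j$, $t_j$ and $M_j$ are algebraic over $\C(E,w_j)$, and we may differentiate these equations in $\Lambda_{F_j/\C}$. For the vector of forms $\omega_j:=dZ_j/(iZ_j)-d\xi_j$ this gives
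\begin{equation}\label{omega}
\omega_j=M_j\,dw_j+\ee(\xi_j)\,dE-d\xi_j .
\end{equation}
These forms are closed and vanish on each $\partial_m$. Consequently $\mathcal L_{\partial_m}\omega_j=0$.

Each $F_n$ is stable under the $\partial_m$. This is clear for $n=0$. Assume it for $F_n$. Differentiating $p(\xi_n+\lambda_n\nu_n)=E$ gives $\partial_m\lambda_n\in F_{n+1}$. The relation $\nu_{n+1}\cdot\partial_m(x_n+t_{n+1}v(\xi_{n+1}))=0$ then gives $\partial_mt_{n+1}\in F_{n+1}$. So $\partial_mx_{n+1}$ has components in $F_{n+1}$, and the chain rule gives $\partial_mK_{n+1}\subset F_{n+1}$.

We prove Theorem \ref{indep} by induction along the base chain. For $n=0$ it holds because $\partial/\partial\eta_a$ and $\partial/\partial E$ vanish on $K_0$. Assume that it holds at rank $n$, and write
\[
F:=F_n,\qquad L:=F_{n+1},\qquad K:=K_{n+1},\qquad\nu:=\nu_n,\qquad\lambda:=\lambda_n .
\]
We also drop the index $n+1$ from $x,\xi,Z,w,M,\omega$. Since $\xi=\xi_n+\lambda\nu$, formula (\ref{omega}) becomes
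\begin{equation}\label{omegarel}
\omega=M\,dx-\nu\,d\lambda\qquad\text{in }\Lambda_{L/F}.
\end{equation}

\subsection{Transcendence of the new frequency}

\begin{lemma}\label{freq}
The $d$ components of $\omega$ are linearly independent in $\Lambda_{L/F}$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Suppose they are not. The space of relations is stable under the $\partial_m$, so $b\cdot\omega=0$ for some $b\in\C^d\setminus\{0\}$, by Lemma \ref{std} ii). Lemma \ref{std} i) gives $d(b\cdot\xi)=(b\cdot\nu)\,d\lambda=0$. By (d), $\lambda\in F$, and so $\xi\in F^d$. The matrix $(\partial_m\xi)$ has rank $d$, and $\partial_mE=v(\xi)\cdot\partial_m\xi$. Therefore $v(\xi)\in F^d$, and hence $Z\in F^d$. We may now regard $\omega$ as a vector of forms on $F$.\medskip

\textbf{Step 2.} By the induction hypothesis, the derivations $\partial/\partial s_a$ of each $K_j$, $j\leq n$, extend to $F$ so as to vanish on all the other generating fields and elements. The same is true of $\partial/\partial\eta_a$, $\partial/\partial E$ and $\partial/\partial\lambda_r$, $r<n$. These derivations commute. Their $F$-span $\mathcal T$ has dimension $2d-1+nd$ and is closed under brackets. It contains the $\partial_m$, by the chain rule.

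For $1\leq j\leq n$, call \emph{block} $j$ the $d$ derivations attached to $K_j$ and $\lambda_{j-1}$. By (\ref{omega}), $\omega_j$ vanishes on the blocks of higher index. On block $j$ its matrix is $(M_j\,\partial x_j/\partial s,\,-\nu_{j-1})$, which is invertible by (c). So the $nd$ components of $\omega_1,\dots,\omega_n$ are independent on $\mathcal T$, and their common kernel is the span of the $\partial_m$. As $\omega$ vanishes on that span,
\[
\omega=\sum_{j=1}^nB_j\omega_j\quad\text{on }\mathcal T
\]
for some matrices $B_j$ over $F$. Applying $\mathcal L_{\partial_m}$ shows that the $B_j$ are constant.\medskip

\textbf{Step 3.} Let $K_*$ be the field generated by $K_0,\dots,K_n$. Every derivation of $F$ over $K_*$ belongs to $\mathcal T$. By Lemma \ref{std} i), we have in $\Lambda_{F/K_*}$
\begin{equation}\label{split}
\frac{dZ}Z=\sum_jB_j\frac{dZ_j}{Z_j},\qquad d\xi=\sum_jB_j\,d\xi_j .
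\end{equation}
If $n=0$, this gives $dZ=0$ and thus $dE=0$, which is false.

Let $n\geq1$. Evaluating the second identity on $\partial/\partial\lambda_r$, $0\leq r<n$, we find that $(I-\sum_{j>r}B_j)\nu_r$ is proportional to $\nu_n$. Since $K_r\cap K_n=\C$, property (d) for $\nu_n$ shows that this vector is zero. Property (d) for $\nu_r$ then gives $\sum_{j>r}B_j=I$. Hence $B_n=I$ and the other $B_j$ vanish.

The first identity in (\ref{split}) is now $dZ/Z=dZ_n/Z_n$. Here $dZ_n/(iZ_n)=\ee(\xi_n)\,dE$, while $dE=v(\xi)\cdot dZ/(iZ)$. We conclude that
\[
v(\xi_{n+1})\cdot\ee(\xi_n)=1
\]
to infinite order at the base chain. By (b), we may move $\xi_n$ and $\xi_{n+1}$ independently on their Fermi surface. Take a nonzero $u\perp v(\xi_n)$. Differentiating first in $\xi_n$ and then in $\xi_{n+1}$, we see that $\ee'(\xi_n)u$ is orthogonal to $v(\xi_{n+1})$ and to $p''(\xi_{n+1})\,v(\xi_{n+1})^\perp$. These span $\R^d$ because $\xi_{n+1}$ is regular. So $\ee'(\xi_n)u=0$, which contradicts the regularity of $\xi_n$.
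\end{proof}

\subsection{Independence of the new mirror}

The following lemma completes the induction.

\begin{lemma}
The natural surjection $(L\otimes_K\Lambda_{K/\C})\oplus L\,d\lambda\to\Lambda_{L/F}$ is injective.
\end{lemma}

\begin{proof}
\textbf{Step 1: the space of relations.} Let $\mathcal N\subset\Lambda_{K/\C}$ consist of the forms that vanish on all the $\partial/\partial s_a$. It is a complement to the span of the $ds_a$. By (c), the map
\[
(\theta,b)\mapsto\theta+b\cdot(M\,dx-\nu\,d\lambda)
\]
identifies $L\otimes_K(\mathcal N\oplus K^d)$ with the space on the left. By (\ref{omegarel}), the kernel then consists of the pairs with $\theta+b\cdot\omega=0$ in $\Lambda_{L/F}$.

For $\theta\in\Lambda_{K/\C}$, the chain rule gives
\[
\mathcal L_{\partial_m}\theta=\sum_a(\partial_ms_a)\,\mathcal L_{\partial/\partial s_a}\theta+\sum_a\theta(\partial/\partial s_a)\,d(\partial_ms_a).
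\]
If $\theta\in\mathcal N$, the last sum vanishes and $\mathcal L_{\partial/\partial s_a}\theta\in\mathcal N$. So, if $(\sum g_\alpha\otimes\theta_\alpha,\,b)$ is in the kernel, then so is
\begin{equation}\label{conn}
\Bigl(\sum_\alpha\partial_mg_\alpha\otimes\theta_\alpha+\sum_{\alpha,a}g_\alpha\,\partial_ms_a\otimes\mathcal L_{\partial/\partial s_a}\theta_\alpha,\ \ \partial_mb\Bigr).
\end{equation}

Let $\mathcal V$ be the set of $L$-linear combinations of the $\partial_m$ which annihilate $s$. Its common kernel in $L$ is $K$. By (\ref{conn}) and Lemma \ref{std} ii), the kernel equals $L\otimes_K\mathcal R$ for a subspace $\mathcal R\subset\mathcal N\oplus K^d$. For the same reasons, its projection to $L^d$ equals $L\otimes_\C B$ for a subspace $B\subset\C^d$.

By Lemma \ref{freq}, $\mathcal R$ projects injectively to $\mathcal N$. We may therefore choose a $K$-linear map $\beta:\mathcal N\to K\otimes_\C B$ such that $b=\beta(\theta)$ for all $(\theta,b)\in\mathcal R$. We must show that $\mathcal R=0$.\medskip

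\textbf{Step 2: two copies.} Let $L'$ be a second copy of $L$ over $K$, and let $\widetilde L$ be the fraction field of $L\otimes_KL'$. This ring is a domain because $K$ is algebraically closed, and $L\cap L'=K$. Primes will denote objects of the second copy.

By Step 1, a $\C$-derivation $D:K\to\widetilde L$ extends to $L$, with $DF=0$ and $D\lambda=\alpha$, if and only if
\begin{equation}\label{ext}
\theta(D)+b\cdot(M\,Dx-\alpha\nu)=0\qquad\text{for all }(\theta,b)\in\mathcal R .
\end{equation}
The same holds for $L'$. Extensions to $L$ and to $L'$ combine into a derivation of $\widetilde L$.

We shall need that \emph{$M-M'$ is invertible}. In the coordinates (a), let $Y_0:=\partial/\partial E$, and let $Y_1$ be a constant vector field that moves only $x_n$. Both belong to $\mathcal V$. By (\ref{rank}), at the base chain and in the decomposition $w^\perp\oplus\R w$,
\[
Y_0M=\begin{pmatrix}A&0\\0&0\end{pmatrix},\qquad Y_1M=\begin{pmatrix}*&c\\c^T&0\end{pmatrix},\qquad c=-\frac{M\,Y_1w}{|w|},
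\]
where $A$ is symmetric and invertible. By (c), we can choose $Y_1$ with $c^TA^{-1}c\neq0$. Then $\det(YM)\neq0$ for $Y:=Y_0+\varepsilon Y_1$ and small $\varepsilon\neq0$. Since $YK=0$, there is a homomorphism $L\otimes_KL'\to L[[T]]$ given by $a\otimes b'\mapsto(e^{TY}a)\,b$. It sends $\det(M-M')$ to $T^d\det(YM)+O(T^{d+1})$, which is not zero.\medskip

\textbf{Step 3: $B=0$.} For $b\in B$, subtracting the two copies of a relation gives $b\cdot(\omega-\omega')=0$ in $\Lambda_{\widetilde L/FF'}$. By Lemma \ref{std} i),
\begin{equation}\label{lam}
(b\cdot\nu)\,d\lambda=(b\cdot\nu')\,d\lambda'\qquad\text{in }\Lambda_{\widetilde L/FF'} .
\end{equation}
The form $\nu_{n+1}\cdot dx$ belongs to $\mathcal N$; let $b_0$ be its image under $\beta$. Consider the following linear system for $(u,\alpha,\alpha')\in\widetilde L^{d+2}$:
\begin{equation}\label{sys}
\begin{aligned}
\nu_{n+1}\cdot u+b_0\cdot(Mu-\alpha\nu)&=0,\\
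b\cdot(Mu-\alpha\nu)&=b\cdot(M'u-\alpha'\nu')\qquad(b\in B).
\end{aligned}
\end{equation}
Given a solution, define a derivation $D$ on $K$ by
\[
Ds_a:=u_a,\qquad\theta(D):=-\beta(\theta)\cdot(Mu-\alpha\nu)\quad(\theta\in\mathcal N),
\]
where $u_a$ is the Cartesian component of $u$ that corresponds to $s_a$. The first equation of (\ref{sys}) gives $Dx=u$. Then (\ref{ext}) holds for $L$ and, by the second equation, for $L'$. So $D$ extends to a derivation of $\widetilde L$ over $FF'$ with $D\lambda=\alpha$ and $D\lambda'=\alpha'$. By (\ref{lam}), every solution of (\ref{sys}) satisfies
\begin{equation}\label{forced}
\alpha\,b\cdot\nu=\alpha'\,b\cdot\nu'\qquad(b\in B).
\end{equation}

Suppose that $B$ contains independent vectors $b_1,b_2$. By (d), the quotient $(b_1\cdot\nu)/(b_2\cdot\nu)$ is a nonconstant element of $K_n$. By (a), it does not belong to $K$, so it differs from its primed copy. Thus (\ref{forced}) implies $\alpha=\alpha'=0$. However, $u:=(M-M')^{-1}(\alpha\nu-\alpha'\nu')$ solves the second line of (\ref{sys}) for all $(\alpha,\alpha')$. The first line is then a single linear condition on $(\alpha,\alpha')$, which has a nonzero solution. This is a contradiction.

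Suppose that $B=\C b$ with $b\neq0$. Take any $u\in K^d$ with $\nu_{n+1}\cdot u=0$, and put
\[
\alpha:=\frac{b\cdot Mu}{b\cdot\nu},\qquad\alpha':=\frac{b\cdot M'u}{b\cdot\nu'} .
\]
This solves (\ref{sys}), because $b_0$ is a multiple of $b$. By (\ref{forced}), $b\cdot Mu=b\cdot M'u$, so this element lies in $K$. Applying $Y_0$ gives $b\cdot(Y_0M)u=0$ for every such $u$. The same is true for $u=w$, so $(Y_0M)b=0$. By (\ref{rank}), $w$ is proportional to the constant vector $b$. This is impossible: by (a) and transversality, the direction of $w$ varies to first order with $x$.\medskip

\textbf{Step 4: $\mathcal R=0$.} We now know that $\mathcal R\subset\mathcal N$. If $f\in F\cap K$, then $df\in\mathcal R\subset\mathcal N$, so $f$ is constant. Thus $F\cap K=\C$, and $F\cap F'=\C$ because $L\cap L'=K$.

Condition (\ref{ext}) is now the same for both copies. Hence every derivation of $L$ over $F$ extends to a derivation of $\widetilde L$ over $FF'$. A finite tuple $y$ of elements of $K$ therefore has the same transcendence degree over $F$ and over $FF'$. Since $F$ is algebraically closed, the locus of $y$ over $F$ remains irreducible over $FF'$, and so it equals the locus of $y$ over $FF'$. By symmetry, this variety is also defined over $F'$. Its smallest field of definition is contained in $F\cap F'=\C$. So $y$ has the same transcendence degree over $\C$ as over $F$.

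This proves that $L\otimes_K\Lambda_{K/\C}\to\Lambda_{L/F}$ is injective. Hence $\mathcal R=0$, and Theorem \ref{indep} follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} N. Anantharaman, Quantum ergodicity on regular graphs, \emph{Comm. Math. Phys.} 353 (2017).

\bibitem{ALM} N. Anantharaman and E. Le Masson, Quantum ergodicity on large regular graphs, \emph{Duke Math. J.} 164 (2015).

\bibitem{Ax} J. Ax, On Schanuel's conjectures, \emph{Ann. of Math.} 93 (1971).

\bibitem{BLS} C. Bordenave, C. Letrouit and M. Sabri, Quantum mixing on large Schreier graphs, arXiv:2601.14182.

\bibitem{CX} H. Cao and S. Xiang, Quantum ergodicity for Dirichlet-truncated operators on $\Z^d$, arXiv:2505.02339.

\bibitem{GL} P. G\'erard and \'E. Leichtnam, Ergodic properties of eigenfunctions for the Dirichlet problem, \emph{Duke Math. J.} 71 (1993).

\bibitem{GMMP} P. G\'erard, P. Markowich, N. Mauser and F. Poupaud, Homogenization limits and Wigner transforms, \emph{Comm. Pure Appl. Math.} 50 (1997).

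\bibitem{HHZ} H. Hu, L.-H. Huang and W. Zou, Ivrii's conjecture and the two-term Weyl law in the plane, arXiv:2612.30032.

\bibitem{JSS} D. Jakobson, Yu. Safarov and A. Strohmaier, The semiclassical theory of discontinuous systems and ray-splitting billiards (with an appendix by Y. Colin de Verdi\`ere), \emph{Amer. J. Math.} 137 (2015).

\bibitem{Ma} F. Maci\`a, Wigner measures in the discrete setting: high-frequency analysis of sampling and reconstruction operators, \emph{SIAM J. Math. Anal.} 36 (2004).

\bibitem{MBH} D. J. Mason, M. F. Borunda and E. J. Heller, Husimi maps in lattices, arXiv:1206.1013.

\bibitem{MS} T. McKenzie and M. Sabri, Quantum ergodicity for periodic graphs, \emph{Comm. Math. Phys.} 403 (2023).

\bibitem{Mi} L. Miller, Refraction of high-frequency waves density by sharp interfaces and semiclassical measures at the boundary, \emph{J. Math. Pures Appl.} 79 (2000).

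\bibitem{Rb} M. Rosenblum, A concrete spectral theory for self-adjoint Toeplitz operators, \emph{Amer. J. Math.} 87 (1965).

\bibitem{Ro} M. Rosenlicht, On Liouville's theory of elementary functions, \emph{Pacific J. Math.} 65 (1976).

\bibitem{SV} Yu. Safarov and D. Vassiliev, \emph{The Asymptotic Distribution of Eigenvalues of Partial Differential Operators}, Amer. Math. Soc., 1997.

\bibitem{SY} A. V. Sobolev and D. Yafaev, Multichannel scattering theory for Toeplitz operators with piecewise continuous symbols, arXiv:1906.09415.

\bibitem{UV} I. Ul\v{c}akar and L. Vidmar, Tight-binding billiards, arXiv:2206.07078.

\bibitem{Yu} P. Yu, Z.-Y. Li, H.-Y. Xu, L. Huang, B. Dietz, C. Grebogi and Y.-C. Lai, GOE statistics in graphene billiards with the shape of classically integrable billiards, arXiv:1612.04501.

\bibitem{Ze} S. Zelditch, Quantum mixing, \emph{J. Funct. Anal.} 140 (1996).

\bibitem{ZZ} S. Zelditch and M. Zworski, Ergodicity of eigenfunctions for ergodic billiards, \emph{Comm. Math. Phys.} 175 (1996).

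\end{thebibliography}

\end{document}
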